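\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}
\usepackage{tikz}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Loewner carpets that bound hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar metric spaces that arise as boundaries of hyperbolic groups. Let $\Gamma_m$ be the Coxeter group on four generators in which the product of any two distinct generators has order $m$. For $m\geq 4$ its boundary is a Sierpi\'nski carpet. We show that, for all large $m$, this boundary attains its Ahlfors regular conformal dimension and is quasisymmetric to a Loewner space. To our knowledge, these are the first Loewner boundaries of hyperbolic groups other than those of rank one symmetric spaces and Fuchsian buildings.
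\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A doubling metric measure space that supports a Poincar\'e inequality, or PI space, carries a differentiable structure \cite{HK98, Ch99}. David and Kleiner \cite{DK} showed that two-dimensional topology restricts this structure: if the blowups are planes, its dimension is at most two, and it equals two only where the measure is rectifiable. They also drew attention to the shortage of examples in which topology and analysis interact in a new way. For manifolds, there has been recent progress on their question in \cite{EBLD, EBM}.

Much of the demand for examples comes from geometric group theory. The boundary of a hyperbolic group has a metric that is canonical up to quasisymmetry. When this class contains a \emph{Loewner} metric, meaning one that is Ahlfors $Q$-regular and supports a $(1,Q)$-Poincar\'e inequality, the analytic theory of quasiconformal maps becomes available. By a theorem of Bonk and Kleiner \cite{BK05}, this happens whenever the Ahlfors regular conformal dimension of the boundary is greater than one and is attained. Yet the groups known to have such a boundary are those acting geometrically on rank one symmetric spaces or on Fuchsian buildings \cite{BP99}. In the latter case the boundary is a Menger curve. This leads to the following problem (see \cite{Bo06, Kl06, BouK13, CEB} for discussion).

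\begin{question}\label{que:main}
Are there other hyperbolic groups whose boundary is quasisymmetric to a Loewner space? In particular, can such a boundary be a Sierpi\'nski carpet?
\end{question}

A special case of our main result answers both parts.

\begin{thm}\label{thm:special}
There is a compact hyperbolic $3$-manifold with non-empty totally geodesic boundary whose limit set is quasisymmetric to a Loewner space.
\end{thm}

To state the main result, let
$$ \Gamma_m=\langle s_1,s_2,s_3,s_4 \mid s_i^2=1,\ (s_is_j)^m=1 \text{ for } i\neq j\rangle, \qquad m\geq 4. $$
This group is generated by the reflections in the four hexagonal faces of the regular truncated tetrahedron in $\HH^3$ with dihedral angles $\pi/m$. It is convex cocompact, and its limit set $\partial\Gamma_m$ is a round Sierpi\'nski carpet.

\begin{thm}\label{thm:main}
There are constants $m_0$ and $C$ such that, for every $m\geq m_0$, the carpet $\partial\Gamma_m$ is quasisymmetric to an Ahlfors $Q_m$-regular $Q_m$-Loewner space. Here $Q_m<2$ is the Ahlfors regular conformal dimension of $\partial \Gamma_m$, and
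$$ 1+\frac{1}{C\log m}\leq Q_m\leq 1+\frac{C}{\log m}. $$
\end{thm}

The content of the theorem is that the dimension is attained. Upper bounds of this order for the dimension appear in \cite{BouK15}.

\begin{cor}\label{cor:main}
There are infinitely many quasi-isometry classes of hyperbolic groups whose boundary is quasisymmetric to a PI carpet that is Ahlfors regular, Loewner, and of analytic dimension one.
\end{cor}

\subsection*{Attainment and related prior work}
Kleiner \cite{Kl06} introduced the combinatorial Loewner property, a discrete and quasisymmetrically invariant form of the Loewner condition. He conjectured that an approximately self-similar space with this property is quasisymmetric to a Loewner space. Bourdon and Kleiner \cite{BouK13} verified the combinatorial property for the standard carpet, the Menger sponge, and many Coxeter groups. Anttila and Eriksson-Bique \cite{AEB, AEB26} gave counterexamples to the conjecture, and attainment for a class of Laakso-type spaces is studied in \cite{AEBR}. David and Eriksson-Bique \cite{DEB} connected the conjecture with the question in \cite{DK}. Theorem \ref{thm:main} establishes the conclusion of the conjecture for the groups $\Gamma_m$.

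Loewner carpets of dimension less than two were first built by Cheeger and Eriksson-Bique \cite{CEB}, using substitution rules designed for the purpose. Here the rule is dictated by the group, and we have no formula for either the metric or its dimension.

Several ideas below come from earlier work. The reflection arguments of Section \ref{sec:modulus} are a quantitative version of those in \cite{BouK13}, written for replacement graphs of the kind used in \cite{AEB}. Kwapisz \cite{Kw20} proposed uniformizing the standard carpet by a $p$-harmonic function and its conjugate. Energy measures appear as candidates for optimal measures in the work of Kajino--Murugan \cite{KM23} and Murugan--Shimizu \cite{MS25}. The rectangle tilings of Section \ref{sec:harmonic} go back to \cite{BSST}, and the annulus argument there is modeled on \cite{HK98}.

\subsection*{Remarks on the proof of Theorem \ref{thm:main}}
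We approximate $\partial\Gamma_m$ by planar graphs $H_n$ and take a $p$-harmonic function $h$ on $H_n$, where $p$ is the critical exponent for modulus. We would like to declare that the diameter of a piece of the carpet is the $p$-th root of the energy of $h$ on that piece. Three ingredients are needed.

The first is a set of modulus estimates whose constants are independent of both $n$ and $m$ (Propositions \ref{prop:uniform} and \ref{prop:connect}).

The second uses planarity. The function $h$ has a conjugate $v$, and we show that $h$ and $v$ cannot both be nearly constant on a connected set (Proposition \ref{prop:ucp}). It follows that the energy measure is doubling. This gives a quasi-metric of the right dimension, but long chains might still have very small length.

The third ingredient rules this out: $h$ alone cannot be nearly constant on a connected set (Proposition \ref{prop:light}). Every arc in $\partial\Gamma_m$ must run through long narrow necks, and each neck is a ladder of smaller necks. Along an arc on which $h$ vanishes, the flux decays into each neck. Decay in the smaller necks forces much faster decay in the larger one. For large $m$ this improves itself without limit, contradicting the second ingredient.

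\subsection*{Structure of the paper}
Section \ref{sec:prelims} fixes notation. Section \ref{sec:graphs} describes the graphs and identifies their limit with $\partial\Gamma_m$. Sections \ref{sec:modulus}, \ref{sec:harmonic} and \ref{sec:level} supply the three ingredients, and Section \ref{sec:proof} proves the results stated above.

\section{Notation and preliminaries}\label{sec:prelims}

\subsection{Metric space notions}
A homeomorphism $f$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)\leq t\,d(x,z)$ implies $d(fx,fy)\leq\eta(t)\,d(fx,fz)$. A compact metric space is \emph{Ahlfors $Q$-regular} if it carries a measure that gives each ball of radius $R$, for $R$ up to the diameter, mass comparable to $R^Q$. The \emph{Ahlfors regular conformal dimension} of a space is the infimum of the $Q$ for which it is quasisymmetric to a $Q$-regular space.

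\begin{thm}[Bonk--Kleiner \cite{BK05}]\label{thm:BK}
Let $Z$ be a compact Ahlfors $Q$-regular space, where $Q>1$ is the Ahlfors regular conformal dimension of $Z$. Suppose that a group acts on $Z$ by uniformly quasi-M\"obius homeomorphisms, without a global fixed point, and cocompactly on distinct triples. Then $Z$ is $Q$-Loewner.
\end{thm}

A non-elementary hyperbolic group acts in this way on every space quasisymmetric to its boundary.

\subsection{Modulus on graphs}
Let $1\leq p\leq 2$ and let $p'$ be the conjugate exponent. A \emph{weight} is a non-negative function $\rho$ on the edges of a graph. We write $\|\rho\|$ for its $\ell^p$ norm and $\|\rho\|_U$ for the norm of its restriction to a subgraph $U$. The \emph{length} $\rho(\gamma)$ of a subgraph $\gamma$ is the sum of $\rho$ over its edges. For a finite family $\mathcal F$ of subgraphs,
$$ \Mod\mathcal F=\inf\{\|\rho\|^p : \rho(\gamma)\geq 1 \text{ for all }\gamma\in\mathcal F\}. $$
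Modulus is subadditive. It is the largest number such that, for every weight $\rho$,
\begin{equation}\label{eqn:short}
\rho(\gamma)\leq (\Mod\mathcal F)^{-1/p}\|\rho\| \quad\text{for some }\gamma\in\mathcal F.
\end{equation}

\subsection{Constants}
We put $a=m-3$ and assume that $a$ is large. The letters $c$ and $C$ denote positive \emph{absolute} constants. The letter $K$ denotes a constant that may depend on $a$, but not on the level of any graph or tile. The distinction matters in Section \ref{sec:level}.

\section{The approximating graphs}\label{sec:graphs}

We define planar graphs $H_0,H_1,\dots$. The vertices of $H_k$ are called \emph{tiles of level $k$}. A tile has type $S$ if it has degree two and type $V$ if it has degree three, and its edges are its \emph{ends}. The graph $H_0$ is a cycle of $2a+6$ tiles of type $S$. To obtain $H_{k+1}$, replace each tile by its \emph{children}, as in Figure \ref{fig:rule}.
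\begin{itemize}
\item An $S$-tile becomes two $V$-tiles joined by a \emph{rung}, which is a chain of $2a+1$ $S$-tiles. Each of the two carries two \emph{half-rails}, which are chains of $a$ $S$-tiles, one pointing to each end.
\item A $V$-tile becomes a cycle of six $V$-tiles, joined alternately by rungs and by chains of $2a-1$ $S$-tiles. Each of the six carries one half-rail. The two half-rails attached to a rung point to the same end.
\end{itemize}
Two half-rails point to each end. Across each edge of $H_k$ we join the half-rails in pairs, without crossing.

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.85]
\draw (-2,1)--(2,1); \draw (-2,-1)--(2,-1); \draw (0,1)--(0,-1);
\fill (0,1) circle (2.5pt); \fill (0,-1) circle (2.5pt);
\node[above] at (-1,1) {$a$}; \node[above] at (1,1) {$a$};
\node[below] at (-1,-1) {$a$}; \node[below] at (1,-1) {$a$};
\node[right] at (0,0) {$2a+1$};
\begin{scope}[xshift=6.5cm]
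\foreach \t in {90,210,330}{
 \draw (\t-30:1.2)--(\t+30:1.2)--(\t+90:1.2);
 \foreach \s in {-30,30}{\draw (\t+\s:1.2)--++(\t:0.9); \fill (\t+\s:1.2) circle (2.5pt);}}
\node at (0,0.75) {\scriptsize $2a+1$};
\node at (0,-1.3) {\scriptsize $2a-1$};
\node at (0.85,1.6) {$a$};
\end{scope}
\end{tikzpicture}
\caption{The children of an $S$-tile and of a $V$-tile. Dots are $V$-tiles, and labels count the $S$-tiles along a segment.}\label{fig:rule}
\end{figure}

A \emph{neck} is a maximal chain of $S$-tiles in $H_k$, for $k\geq1$. It has $2a-1$, $2a$ or $2a+1$ tiles and runs between two faces of $H_k$, its \emph{side faces}. Every face of $H_k$ persists in $H_{k+1}$. Adjacent tiles have equal or adjacent parents, and more strongly:
\begin{equation}\label{eqn:expand}
\text{tiles at distance at most $2a$ have equal or adjacent parents.}
\end{equation}

Let $t$ be a tile of level $k\leq n$. We write $H_n(t)$ for the subgraph formed by the edges of $H_n$ with an endpoint descended from $t$, and similarly for a set of tiles. The edges with exactly one such endpoint form the \emph{interfaces} of $t$, one for each end. The graph $H_n(t)$ depends only on the type of $t$ and on the \emph{depth} $j=n-k$, and we call it $S_j$ or $V_j$. By induction, $S_j$ can be drawn in a rectangle so that both reflections of the rectangle preserve it. Likewise $V_j$ can be drawn in a hexagon so that it is preserved by the dihedral group of order six permuting the ends.

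A \emph{crossing} of $t$ is a path in $H_n(t)$ whose first and last edges lie in different interfaces. A subgraph \emph{crosses} $t$ if it contains a crossing. The tiles of level $k$ crossed by a path, listed in order, form a walk in $H_k$ that starts at or next to the initial tile and finishes at or next to the final one. No two $V$-tiles are adjacent. Hence a path that crosses no $S$-tile of level $k$ stays within distance two of each tile of that level that it meets.

Let $X$ be the set of sequences $(t_k)_{k\geq0}$ in which $t_{k+1}$ is a child of $t_k$, where two sequences are identified if their terms are equal or adjacent at every level. This is an equivalence relation by \eqref{eqn:expand}. Let $X_t$ be the set of points having a representative through $t$. For tiles of the same level, $X_t$ meets $X_{t'}$ exactly when $t$ and $t'$ are equal or adjacent. Fix a representative $(t_k(x))$ of each $x\in X$. Let $k(x,y)$ be the last level at which $t_k(x)$ and $t_k(y)$ are equal or adjacent, or $0$ if there is none. Changing representatives changes it by a bounded amount.

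\begin{lemma}\label{lem:boundary}
For small $\delta>0$ there is a metric on $X$ comparable to $e^{-\delta k(x,y)}$, and $X$ with this metric is quasisymmetric to $\partial\Gamma_m$.
\end{lemma}
\begin{proof}
Put $r=2m=2a+6$, and let $B_0$ consist of $r$ tetrahedra around a common edge. Suppose that $B_k$ is a triangulated ball with all its vertices on the boundary, and that each boundary edge lies in one, two or three tetrahedra. Attach a new tetrahedron to each boundary triangle. At each old boundary edge lying in $i$ tetrahedra of $B_k$, fill the gap between the two new tetrahedra with a fan of $r-i-2$ tetrahedra containing that edge. The result $B_{k+1}$ is again such a ball.

Call each tetrahedron attached to a triangle, together with the three fan tetrahedra next to it, a $V$-tile. Call each remaining fan tetrahedron, and each tetrahedron of $B_0$, an $S$-tile. An edge with $i=1,2,3$ gives a chain of $r-i-4=2a+1,\,2a,\,2a-1$ $S$-tiles, respectively. An $S$-tile contributes two triangles to the new boundary. They share an edge with $i=1$, and their four other edges have $i=2$ and are shared with neighboring tiles. A $V$-tile contributes six triangles around a vertex. The edges at that vertex have $i=1$ and $i=3$ alternately, and the six other edges have $i=2$ and are shared with neighboring tiles. This is the rule in Figure \ref{fig:rule}.

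In $\bigcup B_k$, each triangle lies in two tetrahedra and each edge is surrounded by $r$ of them. Replace each tetrahedron by the regular truncated tetrahedron with dihedral angles $2\pi/r$. We obtain a complete, simply connected hyperbolic manifold with totally geodesic boundary. It develops onto a convex subset of $\HH^3$, tiled by the $\Gamma_m$-translates of one truncated tetrahedron. So the dual graph of $\bigcup B_k$ is the Cayley graph of $\Gamma_m$.

Let $\mathcal X$ be the graph whose vertices are all the tiles, with the edges of the $H_k$ and an edge from each tile to its parent. Sending a tetrahedron to its tile is a quasi-isometry from the Cayley graph to $\mathcal X$. By \eqref{eqn:expand}, any two vertices of $\mathcal X$ are joined by a geodesic that ascends, takes boundedly many steps within one level, and descends. Hence $\partial\mathcal X=X$, and the Gromov product of $x$ and $y$ differs from $k(x,y)$ by a bounded amount. The lemma follows, since quasi-isometries induce quasisymmetries of visual boundaries.
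\end{proof}

\section{Modulus estimates}\label{sec:modulus}

Let $A_j$ be the modulus of the crossings of $S_j$.

\begin{lemma}\label{lem:exponent}
There is an exponent $p\in(1,2)$ for which $\lim A_j^{1/j}=1$. For this $p$ we have $A_j\geq c$ for all $j$. Moreover $(9a)^{p-1}\geq 2$, and the number $\lambda=(2a)^{p-1}$ satisfies $3/2\leq\lambda\leq C$.
\end{lemma}
\begin{proof}
Let $p\in[1,2]$, and let $\rho_k$ and $\rho_j$ be optimal weights for $A_k$ and $A_j$. On each $S$-tile $\sigma$ of $S_k$ place a copy of $\rho_j$, multiplied by the sum of $\rho_k$ over the two edges at $\sigma$, and add these weights. Given a crossing of $S_{k+j}$, the tiles that it crosses contain a crossing of $S_k$, and each edge of the latter is incident to one of its $S$-tiles. So the new weight is admissible, and
$$ A_{k+j}\leq CA_kA_j. $$
Thus $\alpha(p)=\lim A_j^{1/j}$ exists, and $\alpha(p)^j\leq CA_j$. As $S_j$ has at most $(Ca)^{j+1}$ edges, H\"older's inequality shows that $\alpha$ is continuous in $p$.

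The graph $S_1$ has at most $7a$ edges, and each crossing has at least $2a$. Hence $\alpha(p)\leq CA_1\leq C(2a)^{1-p}$. On the other hand, any two ends of a tile are joined by two disjoint paths of children, each with at most $9a$ vertices. By induction $S_j$ has $2^j$ disjoint crossings with at most $2(9a)^j$ edges each. Hence $\alpha(p)\geq 2(9a)^{1-p}$.

So $\alpha(1)>1>\alpha(2)$, and we may choose $p$ with $\alpha(p)=1$. The two bounds give $\lambda\leq C$ and $(9a)^{p-1}\geq2$. The first shows that $p\to1$ as $a\to\infty$, and then the second gives $\lambda\geq 3/2$.
\end{proof}

We fix this $p$ for the rest of the paper. Note that $a^{1/p'}\leq\lambda\leq C$.

\subsection{Webs}
The \emph{tripod} $Y(w)$ of a $V$-tile $w$ consists of $w$ and the first $a+1$ tiles of each of its three necks, which form its \emph{legs}. Let $Y^+(w)$ be defined in the same way with $a+2$ tiles. We write $Y_j$ for the graph of a tripod at depth $j$. It has three \emph{mirror lines}, one along each leg, and the reflections in any two of them generate its dihedral symmetry group.

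\begin{definition}
A \emph{web} of depth $j$ is a connected subgraph of $Y_j$ that is invariant under the dihedral group and contains an edge of the outer interface of each leg. Let $W_j$ be the modulus of the family of webs.
\end{definition}

A web has a well-defined copy at each $V$-tile of any given level. The only web of depth $0$ is the whole tripod.

\begin{lemma}\label{lem:webs}
\begin{enumerate}[(i)]
\item The copies of a web at the two ends of a neck intersect.
\item Let $w_1,\dots,w_N$ be $V$-tiles of level $n-j$, and let $\rho$ be a weight on $H_n$. There is a web of depth $j$ whose copies at these tiles have total length at most
$$ W_j^{-1/p}\sum_i\|\rho\|_{Y(w_i)}\leq CN^{1/p'}W_j^{-1/p}\|\rho\|_{\bigcup_i Y(w_i)}. $$
\item Place one web of depth $j-1$ at all $V$-children of the tiles of $Y(w)$. The union of these copies is connected, lies in $Y^+(w)$, and meets every web of depth $j$ at $w$.
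\end{enumerate}
\end{lemma}
\begin{proof}
Within the neck, the two copies in (i) are exchanged by the reflection in its middle line. Each of them reaches that line, so they meet there.

For (ii), pull $\rho$ back to $Y_j$ from each tripod, add the results, and apply \eqref{eqn:short}. The second inequality follows from H\"older's inequality and the bounded overlap of tripods.

In (iii), the union is connected by (i). A connected subgraph that is invariant under the rotation of order three contains a closed curve with non-zero winding number about the center: join a point to its image, and rotate. So the given web contains such a curve, and so does the union of the six copies at the children of $w$. Both curves lie in $Y(w)$. If they are disjoint, one separates the other from the outer interfaces. The given web and the union of all the copies are both connected and both reach these interfaces, so they intersect.
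\end{proof}

\begin{prop}\label{prop:uniform}
For all $j$ we have $c\leq A_j\leq C$ and $c\leq W_j\leq C$.
\end{prop}
\begin{proof}
\emph{Step 1.} Call a connected subgraph of $Y_j$ \emph{good} if it meets two mirror lines and crosses the first tile of some leg. We claim that
\begin{equation}\label{eqn:good}
cW_{j-1}\leq\Mod\{\text{good subgraphs of }Y_j\}\leq CW_j,
\end{equation}
where the first inequality is for $j\geq1$.

Given a good subgraph, extend its crossing of the first tile along the whole leg by successive reflections in the interfaces, and take the orbit under the dihedral group. The result is a web. It is connected because the subgraph meets its images under two generating reflections. Given a weight $\rho$, sum its six symmetric images, and add to this the $a+1$ pullbacks of that sum from the tiles of each leg to the first tile. The new weight has norm at most $Ca^{1/p'}\|\rho\|\leq C\|\rho\|$, and the length it gives to a good subgraph bounds the $\rho$-length of the resulting web. This proves the second inequality.

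For the first, place one web of depth $j-1$ at the twelve $V$-children of the central tile and of the first tiles of the legs. The union is good, and Lemma \ref{lem:webs}(ii) bounds its length.

\emph{Step 2.} We claim that $A_{k+j}\geq cA_kW_j$ for $k\geq1$. Let $\rho$ be a weight on $S_{k+j}$, extended by zero. Give each edge of $S_k$ at a $V$-tile $w$ the weight $\|\rho\|_{Y(w)}$, and give the other edges weight zero. By \eqref{eqn:short}, some crossing of $S_k$ satisfies
$$ \sum_w\|\rho\|_{Y(w)}\leq CA_k^{-1/p}\|\rho\|, $$
where the sum is over its $V$-tiles. Place one web at all these tiles, chosen by Lemma \ref{lem:webs}(ii). The union is connected and reaches past both ends of $S_{k+j}$. It therefore contains a crossing of length at most $C(A_kW_j)^{-1/p}\|\rho\|$, which proves the claim.

Iterating gives $A_{1+ij}\geq(cW_j)^iA_1$. Since $\lim A_j^{1/j}=1$, we get $W_j\leq C$ for $j\geq1$. This bound is trivial for $j=0$.

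\emph{Step 3.} Shorten two legs of $Y_j$ to $a-1$ tiles. A \emph{passage} is a path in the resulting graph that joins the outer interfaces of the two short legs. Let $P_j$ be the modulus of the passages. A crossing of $S_{j+1}$ runs along one of two half-rails to a $V$-child, and then goes a distance $a-1$ into one of the two other necks there. Hence $A_{j+1}\leq4P_j$.

Every passage meets the mirror line that exchanges the two short legs. At depth $0$ it meets all three mirror lines. Suppose that $j\geq1$ and that a passage is not good. Then it misses the other two mirror lines, so it is confined to the strip along the face between the short legs. This strip contains $2a$ $V$-children in a row, the chains between them, and the adjacent halves of their rungs. The passage therefore contains a passage of depth $j-1$ at each of these $2a$ children, in pairwise disjoint regions. Averaging the $2a$ optimal weights shows that the passages that are not good have modulus at most $\lambda^{-1}P_{j-1}$. With \eqref{eqn:good}, this gives $P_j\leq\lambda^{-1}P_{j-1}+CW_j$ and $P_0\leq CW_0$. Thus
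$$ c\leq A_{j+1}\leq C\sum_{i=0}^{j}(2/3)^iW_{j-i}. $$
By Step 2, $A_{j+1}\leq C$, and also $W_{j-i}\geq c$ for some $i\leq C$. Then \eqref{eqn:good} gives $W_j\geq c$.
\end{proof}

We call the optimal weight for $A_j$, placed on an $S$-tile, the \emph{crossing weight} of that tile. Its norm is at most $C$.

\subsection{Joining connected sets}

\begin{prop}\label{prop:connect}
Let $t$ and $t'$ be $S$-tiles of level $k<n$, joined by a path of $D$ tiles, and let $U$ consist of these tiles and their neighbors. Let $E,F\subset H_n$ be connected subgraphs that cross $t$ and $t'$, respectively. For every weight $\rho$ there is a connected subgraph $\gamma\subset H_n(U)$ that meets $E$ and $F$, crosses an $S$-tile of level $k+1$, and satisfies
$$ \rho(\gamma)\leq CD\|\rho\|_U. $$
\end{prop}
\begin{proof}
Place one web at all $V$-children of the $D$ tiles. The union is connected and crosses an $S$-tile of level $k+1$. By Lemma \ref{lem:webs}(ii) and Proposition \ref{prop:uniform}, we can make its length at most $CD\|\rho\|_U$. We now join it to $E$, and $F$ is treated in the same way.

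Since $E$ crosses $t$, it crosses all $a$ tiles of a half-rail of some $V$-child $w_0$ of $t$. Suppose that $w_i$ is a $V$-tile of level less than $n$ and that $E$ crosses at least $a$ $S$-tiles of $Y(w_i)$. Let $\gamma_i$ be a union as in Lemma \ref{lem:webs}(iii). It consists of at most $Ca$ copies, so we can arrange that
$$ \rho(\gamma_i)\leq Ca^{1/p'}\|\rho\|_{Y^+(w_i)}\leq C\|\rho\|_{Y^+(w_i)}. $$
Each $S$-tile crossed by $E$ has a $V$-child with a half-rail crossed by $E$. The sets $Y^+$ of these children lie in $Y^+(w_i)$ and have bounded overlap. So one of the children, $w_{i+1}$, satisfies
$$ \|\rho\|_{Y^+(w_{i+1})}\leq (C/a)^{1/p}\|\rho\|_{Y^+(w_i)}\leq\tfrac12\|\rho\|_{Y^+(w_i)}. $$
The subgraph $\gamma_i$ meets every web at $w_i$ and contains a web at $w_{i+1}$. When $w_i$ reaches level $n$, its web is the whole tripod, which meets $E$. Adding all the $\gamma_i$ increases the length by at most $C\|\rho\|_U$.
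\end{proof}

\begin{lemma}\label{lem:small}
Let $\tau$ be a tile of level $k+l\leq n$, with $l\geq2$. There is a weight of norm at most $Cl^{-1/p'}$ that gives length at least $1$ to every connected subgraph of $H_n$ that comes within two tiles of $\tau$ and crosses some $S$-tile of level $k+1$.
\end{lemma}
\begin{proof}
For $2\leq i\leq l$, let $\tau_i$ be the ancestor of $\tau$ of level $k+i$. The projection of such a subgraph to $H_{k+i}$ comes within distance two of $\tau_i$ and has diameter at least $2a$. So the subgraph crosses an $S$-tile at distance between $3$ and $6$ from $\tau_i$. Let $\rho_i$ be the sum of the crossing weights of these tiles. Then $\|\rho_i\|\leq C$, and the $\rho_i$ have disjoint supports by \eqref{eqn:expand}. Take their average.
\end{proof}

\section{A harmonic function and its conjugate}\label{sec:harmonic}

The graph $H_n$ lies in the annulus between the two faces of $H_0$. In this section and the next we replace it by its infinite cyclic cover, which lies in a strip, and keep the notation $H_n$. The results of Section \ref{sec:modulus} are local and remain valid.

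Let $h=h_n$ minimize the energy $\sum_e|dh(e)|^p$ of one period, among functions on the vertices that increase by $1$ under the deck transformation. Then the flow $|dh|^{p-2}dh$ has zero divergence. It follows that the component of $\{h\geq h(z)\}$ containing a vertex $z$ is infinite, since otherwise there would be a net flow across its boundary. So $z$ is the start of an infinite path on which $h\geq h(z)$, and of one on which $h\leq h(z)$. We refer to this as the \emph{maximum principle}.

By planarity there is a periodic function $v$ on the faces such that, for each edge $e$ oriented in the direction of increasing $h$,
$$ v(\text{face to the left of }e)-v(\text{face to the right of }e)=|dh(e)|^{p-1}. $$
Let $R_e\subset\RR^2$ be the rectangle spanned by the values of $h$ at the endpoints of $e$ and the values of $v$ on its two faces. It has width $|dh(e)|$, height $|dh(e)|^{p-1}$, and area $|dh(e)|^p$.

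We call a real number $y$ a \emph{height} if it is not one of the finitely many values of $v$. The \emph{flow line} $\gamma_y$ consists of the edges that separate $\{v<y\}$ from $\{v>y\}$. In the annulus these edges form disjoint cycles. When the cycles are oriented with $\{v>y\}$ on the left, $h$ increases along them, so each winds once around the annulus in the positive direction. There cannot be two, because the faces between consecutive cycles would lie both above and below $y$. Thus $\gamma_y$, if non-empty, is a single bi-infinite path along which $h$ is strictly monotone. In particular, \emph{the rectangles $R_e$ have disjoint interiors}.

For a connected subgraph $E$, the \emph{$v$-range} of $E$ is the smallest interval containing the values of $v$ on all faces incident to a vertex of $E$. Its length is written $\osc_Ev$. If a height $y$ is in the $v$-range of $E$, then $\gamma_y$ meets $E$. The \emph{size} of $E$ is
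$$ s(E)=\max\left\{\osc_Eh,\ (\osc_Ev)^{1/(p-1)}\right\}. $$
For a tile $t$, put $s(t)=s(H_n(t))$. Let $\mu(t)$ be the energy of $H_n(t)$, with interface edges counted with weight one half, so that $\mu$ is additive over children.

\begin{lemma}\label{lem:flux}
Let $\sigma$ be an $S$-tile and let $\math I$ be a measurable set of heights. Suppose that for each $y\in \math I$ the flow line $\gamma_y$ contains a crossing of $\sigma$ along which $h$ varies by at most $M$. Then
$$ |\math I|\leq CM^{p-1}\quad\text{and}\quad|\math I|\leq C\mu(\sigma)^{1/p'}. $$
\end{lemma}
\begin{proof}
Let $\theta(e)$ be the measure of the set of $y\in \math I$ whose chosen crossing contains $e$. Then $\theta\leq|dh|^{p-1}$. Integrating the crossing weight over the flow lines gives $|\math I|\leq C\|\theta\|_{p'}$. Finally $\sum\theta^{p'}\leq\sum\theta\,|dh|$, and the last sum is at most both $M|\math I|$ and $2\mu(\sigma)$.
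\end{proof}

The next proposition is a quantitative form of unique continuation.

\begin{prop}\label{prop:ucp}
There are $l_0$ and $K$, depending only on $a$, with the following property. Let $E\subset H_n$ be a connected subgraph that crosses an $S$-tile $t$ of level $k\leq n-l_0$. Let $U$ consist of the tiles within distance $20a$ of $t$. Then $s(H_n(U))\leq Ks(E)$.
\end{prop}
\begin{proof}
Fix $w>s(E)$, and put $w_j=2^jw$ and $u_j=w_j^{p-1}$. After adding constants to $h$ and $v$, we have $|h|\leq w_0$ on $E$, and the $v$-range of $E$ lies in $[-u_0,u_0]$. It suffices to find $J$, depending only on $a$, such that $|h|\leq w_J$ on $H_n(U)$ and the $v$-range of $H_n(U)$ lies in $[-u_J,u_J]$.

Suppose that this fails for some $J$. Then an infinite path $F$ meets $H_n(U)$, and either $|h|>w_J$ on $F$, or $F=\gamma_y$ with $|y|>u_J$. The path $F$ crosses an $S$-tile of level $k$ within distance two of $U$. Let $U'$ consist of the tiles within distance $30a$ of $t$. Let $\Gamma$ be the family of connected subgraphs of $H_n(U')$ that meet $E$ and $F$ and cross an $S$-tile of level $k+1$. By Proposition \ref{prop:connect},
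\begin{equation}\label{eqn:lower}
\Mod\Gamma\geq1/K.
\end{equation}
We build an admissible weight of small norm from nested rectangles around the origin of the $(h,v)$-plane.

\emph{Vertical sides.} For $1\leq j\leq J$, define $\rho_j(e)$ as follows. If $v\in[-u_j,u_j]$ on both faces of $e$, it is the measure of the part of the interval $h(e)$ on which $w_{j-1}\leq|h|\leq w_j$, divided by $w_{j-1}$. Otherwise it is zero. As the rectangles have disjoint interiors,
$$ \|\rho_j\|^p\leq w_{j-1}^{-p}\cdot2w_{j-1}\cdot2u_j\leq8. $$
If $\rho_j(e)>0$, then $|dh(e)|^{p-1}\leq2u_j$, so the maximum of $|h|$ on $e$ lies between $w_{j-1}$ and $Kw_j$. Hence each edge is in the support of at most $K$ of the $\rho_j$.

\emph{Horizontal sides.} For a height $y$ with $u_{j-1}<|y|<u_j$, let $\sigma_y$ be the part of $\gamma_y$ spanned by the vertices with $|h|\leq w_j$. It is a path, possibly empty. Let $\mathcal E_j$ be the set of edges of these paths. Their rectangles lie in $[-w_j,w_j]\times[-3u_j,3u_j]$ and leave the strip $|v|\leq u_{j-1}$. So each edge belongs to at most $K$ of the sets $\mathcal E_j$.

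Let $l\geq2$ be an integer to be chosen, with $k+l\leq n$. Let $\rho_*$ be the sum of the crossing weights of the $S$-tiles of level $k+l$ that descend from $U'$ or from its neighbors. Its norm is bounded in terms of $a$ and $l$. By H\"older's inequality,
$$ \int_{u_{j-1}<|y|<u_j}\rho_*(\sigma_y)\,dy\leq\|\rho_*\|_{\mathcal E_j}\Big(\sum_{e\in\mathcal E_j}|dh(e)|^p\Big)^{1/p'}\leq K\|\rho_*\|_{\mathcal E_j}\,(u_j-u_{j-1}). $$
Therefore, for all $j$ outside a set whose cardinality is bounded in terms of $a$ and $l$, there are heights $y_j^+\in(u_{j-1},u_j)$ and $y_j^-\in(-u_j,-u_{j-1})$ with $\rho_*(\sigma_{y_j^\pm})<1$. Let $\mathcal J$ be the set of such $j\leq J$.

If $\sigma_{y_j^\pm}$ meets $H_n(U')$, then it stays within distance two of a single tile of level $k+l$. By Lemma \ref{lem:small} there is a weight $\rho_j^\pm$, of norm at most $Cl^{-1/p'}$, that gives length at least $1$ to every member of $\Gamma$ meeting $\sigma_{y_j^\pm}$.

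\emph{Conclusion.} Let $\gamma\in\Gamma$ and $j\in\mathcal J$, and follow a path in $\gamma$ from $E$ to $F$. Until it meets one of the two flow lines $\gamma_{y_j^\pm}$, all faces incident to it have $v\in(y_j^-,y_j^+)$. By the choice of $F$, there is a first vertex that lies on one of these flow lines or has $|h|>w_j$. If $|h|\leq w_j$ at this vertex, then it lies on $\sigma_{y_j^+}$ or $\sigma_{y_j^-}$. Otherwise $\rho_j(\gamma)\geq1$. So the weight
$$ \rho=\frac1{\#\mathcal J}\sum_{j\in\mathcal J}\left(\rho_j+\rho_j^++\rho_j^-\right) $$
is admissible for $\Gamma$, and $\|\rho\|\leq K(\#\mathcal J)^{-1/p'}+Cl^{-1/p'}$. Choosing first $l=l_0$ and then $J$ large, in terms of $a$ alone, contradicts \eqref{eqn:lower}.
\end{proof}

\begin{cor}\label{cor:doubling}
There are $l_1$ and $K$, depending only on $a$, such that the following hold for tiles of level at most $n-l_1$.
\begin{enumerate}[(i)]
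\item If $t'$ is a neighbor or a child of $t$, then $s(t)/K\leq s(t')\leq Ks(t)$.
\item We have $s(t)^p/K\leq\mu(t)\leq s(t)^p$.
\item If $t'$ is a child of $t$, then $\mu(t')\leq(1-1/K)\mu(t)$.
\end{enumerate}
\end{cor}
\begin{proof}
The children of a tile and of a neighbor all lie within distance $20a$ of each other. Part (i) follows by applying Proposition \ref{prop:ucp} to $S$-children. The upper bound in (ii) holds because the rectangles of $H_n(t)$ have disjoint interiors and lie in a box with sides $s(t)$ and $s(t)^{p-1}$.

For the lower bound, let $\sigma$ be the middle tile of a rung of $t$. Each flow line meeting $H_n(\sigma)$ crosses an $S$-tile within distance two of $\sigma$. By Lemma \ref{lem:flux}, the $v$-range of $H_n(\sigma)$ has length at most $C\mu(t)^{1/p'}$. Next, apply the maximum principle at the points of $H_n(\sigma)$ where $h$ is largest and smallest, and apply Proposition \ref{prop:connect} to the two resulting paths, with $\rho=|dh|$. This shows that $h$ oscillates by at most $C\mu(t)^{1/p}$ on $H_n(\sigma)$. Hence $s(\sigma)^p\leq K\mu(t)$, and (ii) follows from (i).

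Part (iii) follows by applying (i) and (ii) to a different child of $t$.
\end{proof}

In particular, all these tiles have positive size, and $s$ decays geometrically with the level.

\section{Level sets}\label{sec:level}

\begin{prop}\label{prop:light}
If $a$ is large enough, there are $l_2$ and $K$, depending only on $a$, with the following property. If $E\subset H_n$ is a crossing of an $S$-tile $t$ of level at most $n-l_2$, then $\osc_Eh\geq s(t)/K$.
\end{prop}

The proof occupies this section. Suppose that the proposition fails. Then there are $S$-tiles $t_i$ in graphs $H_{n_i}$, with depths tending to infinity, and crossings $E_i$ with $\osc_{E_i}h_{n_i}=o(s(t_i))$.

Divide $h_{n_i}$ by $s(t_i)$ and its conjugate by $s(t_i)^{p-1}$, and add constants so that both vanish somewhere on $E_i$. Call the results $h_i$ and $v_i$. Identify each $X_{t_i}$ with one fixed copy $T$. We regard $h_i$ and $v_i$ as functions on $T$, by evaluating them at a tile of level $n_i$ containing the given point and at an incident face. By Corollary \ref{cor:doubling}, a subsequence converges uniformly to continuous functions $h$ and $v$ on $T$.

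From now on, levels are counted from $t_i$, and we identify tiles and necks with the corresponding subsets of $T$. Each fixed tile has energy bounded below independently of $i$, and this energy is at most the product of the oscillations of $h_i$ and $v_i$. Therefore
\begin{equation}\label{eqn:positive}
\osc_\sigma v>0\quad\text{for every tile }\sigma\subset T.
\end{equation}
By Proposition \ref{prop:ucp}, $s(E_i)\geq1/K$. After passing to a further subsequence, the $v_i$-ranges of the $E_i$ converge to an interval $[y_0,y_1]$ with $y_0<y_1$.

\begin{lemma}\label{lem:arc}
The set $Z=\{h=0,\ y_0<v<y_1\}\subset T$ is mapped homeomorphically onto $(y_0,y_1)$ by $v$.
\end{lemma}
\begin{proof}
Let $y\in(y_0,y_1)$. Taking limits of vertices of $E_i$ gives a point with $h=0$ and $v=y$. By compactness, it suffices to show that this point is unique.

Fix a small $\delta>0$. For large $i$, the path $E_i$ has a subpath $E_i'$ whose $v_i$-range contains $[y-\delta,y+\delta]$ and lies in $[y-2\delta,y+2\delta]$. Let $z$ be a point with $h(z)=0$ and $v(z)=y$. Choose a small tile $\tau$ containing $z$ on which $|h_i|<\delta$ and $|v_i-y|<\delta$ for large $i$. Some flow line meets $H_{n_i}(\tau)$ at a height in its $v_i$-range, and this flow line also meets $E_i'$. On the segment between them we have $|h_i|\leq\delta$, by monotonicity. Each edge of the segment thus carries flow at most $(2\delta)^{p-1}$. So the $v_i$-range of the segment has length at most $C\delta^{p-1}$.

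If $z'$ is a second such point, then small tiles around $z$ and $z'$ lie in a connected subgraph whose size tends to zero with $\delta$, uniformly for large $i$. If $z\neq z'$, this subgraph crosses an $S$-tile near $z$ whose level does not depend on $\delta$ or $i$. That contradicts Proposition \ref{prop:ucp} and Corollary \ref{cor:doubling}(i).
\end{proof}

For a compact set $B\subset\{y_0<v<y_1\}$, put
$$ \Lambda(B)=|v(Z\cap B)|. $$
This is the flux through the part of the zero set in $B$. By Lemma \ref{lem:arc}, it is additive over disjoint sets.

A neck is \emph{traversed} if it lies in $\{y_0<v<y_1\}$ and contains a subarc of $Z$ joining its two ends. Traversed necks exist at all deep levels, since a fixed subarc of $Z$ meets more than one $V$-tile of each such level. Every traversed neck $N$ has $\Lambda(N)>0$.

\begin{lemma}\label{lem:window}
There are absolute constants $k_0$ and $C$ such that, if $B$ is a union of $k_0$ consecutive tiles of a traversed neck and $\sigma$ is its middle tile, then
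$$ \osc_\sigma v\leq C\Lambda(B). $$
\end{lemma}
\begin{proof}
Let $B$ consist of the tiles $\sigma_1,\dots,\sigma_k$, with $k$ odd and large. Let $M$ be the maximum of $|h|$ on the five middle tiles. A flow line that meets $\sigma$ crosses one of these five. So Lemma \ref{lem:flux} gives $\osc_\sigma v\leq CM^{p-1}$. In particular $M>0$, and we may assume that the maximum is attained where $h$ is positive. It remains to show that $M^{p-1}\leq C\Lambda(B)$.

Fix $0<\eta<M/4$ and take $i$ large. The tiles of level $n_i$ that meet $Z$ contain a path that crosses every $\sigma_j$ and on which $|h_i|\leq\eta$. By the maximum principle, a path on which $h_i\geq M/2$ crosses at least $k/3$ of the tiles $\sigma_3,\dots,\sigma_{k-2}$. Let $g$ be the truncation of $h_i$ to $[\eta,M/2]$. In each of these tiles, apply Proposition \ref{prop:connect} to the two paths, with $D=1$ and $\rho=|dg|$. Summing, we obtain
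$$ ckM^p\leq\sum_e|dg(e)|^p\leq\sum_e|dg(e)|\,|dh_i(e)|^{p-1}\leq M|\math I|. $$
Here $e$ runs over the edges of $\sigma_2,\dots,\sigma_{k-1}$, and $\math I$ is the set of heights whose flow line contains such an edge with $dg(e)\neq0$.

For $y\in \math I$, follow $\gamma_y$ from that edge in the direction of decreasing $h_i$. One possibility is that it crosses $\sigma_1$ or $\sigma_k$ while $0\leq h_i\leq M$. By Lemma \ref{lem:flux}, these heights have measure at most $CM^{p-1}$. Otherwise it reaches a vertex in $B$ with $|h_i|\leq\eta$. Then $y$ is within $\eta$ of the set $v(B\cap\{|h|\leq2\eta\})$. Letting $i\to\infty$ and then $\eta\to0$ gives
$$ ckM^{p-1}\leq\Lambda(B)+CM^{p-1}. $$
All constants here are absolute. Take $k=k_0$ so large that the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:light}]
Define
$$ \varepsilon=\sup_N\ \min_{\sigma}\ \frac{\osc_\sigma v}{\Lambda(N)}, $$
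where $N$ runs over the traversed necks of all levels and $\sigma$ over the tiles of $N$. By \eqref{eqn:positive}, $\varepsilon>0$. A neck contains at least $a/k_0$ disjoint unions of $k_0$ consecutive tiles. So Lemma \ref{lem:window} and the additivity of $\Lambda$ give
\begin{equation}\label{eqn:start}
0<\varepsilon\leq C/a.
\end{equation}
We now show that this bound improves itself.

Let $N$ be a traversed neck, with tiles $\sigma_1,\dots,\sigma_L$. In each traversed neck $N'\subset N$ of the next level, \emph{mark} a tile on which $v$ oscillates by at most $\varepsilon\Lambda(N')$. Let $w$ be a $V$-child of one of $\sigma_2,\dots,\sigma_{L-1}$. The three necks at $w$ lie in $N$. Let $J(w)$ be the smallest interval containing the values of $v$ on the marked tiles of these necks, which is empty if there are none. Any two necks at $w$ share a side face, and the value of $v$ on that face is attained on every tile of both necks. Hence
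\begin{equation}\label{eqn:J}
|J(w)|\leq\varepsilon\sum_{N'\text{ at }w}\Lambda(N').
\end{equation}

We claim that if $N'$ is a neck joining two such tiles $w$ and $w'$, then
\begin{equation}\label{eqn:trap}
v(Z\cap w)\subset J(w)\quad\text{and}\quad v(Z\cap N')\subset J(w)\cup J(w').
\end{equation}
Let $z$ be a point of $Z$ in $w$ or in $N'$. If $z$ is in a marked tile, there is nothing to prove. Otherwise follow $Z$ from $z$ in both directions until it first meets a marked tile. The arc $Z$ leaves $N$ in both directions. It cannot pass from one end of a neck to the other without meeting the marked tile of that neck. So there are two possibilities for the resulting subarc. Either it meets exactly one $V$-tile of this level, and both its endpoints lie in marked tiles of necks at that tile. Or it stays in $N'$, and both its endpoints lie in the marked tile of $N'$. Since $v$ is monotone along $Z$, the value $v(z)$ lies between the values at the endpoints. This proves \eqref{eqn:trap}.

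For $2\leq j\leq L-1$, let $b_j$ be the larger of the numbers $|J(w)|$ for the two $V$-children $w$ of $\sigma_j$. By \eqref{eqn:J} and \eqref{eqn:start}, $b_j\leq3\varepsilon\Lambda(N)\leq\Lambda(N)$. By \eqref{eqn:J} and \eqref{eqn:trap},
$$ b_j\leq6\varepsilon\max\{b_{j-1},b_j,b_{j+1}\}\qquad\text{for }3\leq j\leq L-2. $$
By induction, $b_j\leq(6\varepsilon)^{d}\Lambda(N)$, where $d=\min\{j-2,L-1-j\}$.

Let $B$ consist of $k_0$ consecutive tiles in the middle of $N$. As $L\geq2a-1$, these tiles and their neighbors have $d\geq a/2$. So \eqref{eqn:trap} gives $\Lambda(B)\leq C(6\varepsilon)^{a/2}\Lambda(N)$. Apply Lemma \ref{lem:window} to $B$ and take the supremum over $N$. We obtain
$$ \varepsilon\leq C(6\varepsilon)^{a/2}. $$
Since the constants are absolute, this contradicts \eqref{eqn:start} when $a$ is large.
\end{proof}

\begin{rmk}
The constants $K$ in Section \ref{sec:harmonic} may grow very fast with $a$. In this section they were used only qualitatively, to form the limit and to prove \eqref{eqn:positive} and Lemma \ref{lem:arc}. The numerical input is Lemma \ref{lem:window}, which rests on the absolute constants of Section \ref{sec:modulus}.
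\end{rmk}

\section{Proofs of Theorem \ref{thm:main} and its consequences}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We return to the finite graphs $H_n$. Multiply each $h_n$ by a constant so that its total energy is $1$. Pass to a subsequence along which the energy of every tile $t$ converges, and call the limit $\mu(t)$. These limits are additive over children. They therefore define a measure on the space of descending sequences of tiles, whose image on $X$ we also call $\mu$. Put
$$ \ell(t)=\mu(t)^{1/p}. $$
By Corollary \ref{cor:doubling}, the values of $\ell$ on adjacent tiles are comparable. If $t'$ is a child of $t$, then
\begin{equation}\label{eqn:ratio}
\ell(t)/K\leq\ell(t')\leq(1-1/K)\ell(t).
\end{equation}

\emph{The metric.} For $x,y\in X$, let $d(x,y)$ be the infimum of $\sum_i\ell(t_i)$ over finite sequences of tiles $t_1,\dots,t_N$, of any levels, such that $x\in X_{t_1}$, $y\in X_{t_N}$, and consecutive sets $X_{t_i}$ intersect. We claim that for $x\neq y$ and $k=k(x,y)$,
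\begin{equation}\label{eqn:metric}
\ell(t_k(x))/K\leq d(x,y)\leq K\ell(t_k(x)).
\end{equation}
The upper bound is immediate. For the lower bound, fix a sequence as above, and lift it to the cyclic cover. For large $n$, the union of the subgraphs $H_n(t_i)$ is connected. It contains tiles of level $n$ around both $x$ and $y$. So it crosses an $S$-tile $\sigma$ of level $k+3$ whose distance from $t_{k+3}(x)$ is bounded. Proposition \ref{prop:light} shows that $h_n$ oscillates by at least $s(\sigma)/K$ on the union. This oscillation is at most $\sum_is(t_i)$. Letting $n\to\infty$ and using Corollary \ref{cor:doubling} proves \eqref{eqn:metric}.

Thus $d$ is a metric. By \eqref{eqn:ratio} and \eqref{eqn:metric}, the ratio $d(x,y)/d(x,z)$ is bounded above and below by exponential functions of $k(x,z)-k(x,y)$. By Lemma \ref{lem:boundary}, $(X,d)$ is quasisymmetric to $\partial\Gamma_m$.

\emph{Ahlfors regularity.} Given $x$ and a small $R>0$, let $k$ be the first level with $\ell(t_k(x))\leq R$. By \eqref{eqn:ratio} and \eqref{eqn:metric} there is an integer $l$, depending only on $a$, such that the ball $B(x,R)$ contains $X_{t_{k+l}(x)}$ and is covered by the sets $X_t$ with $t$ equal or adjacent to $t_{k-l}(x)$. The measure of $X_t$ lies between $\mu(t)$ and the sum of $\mu$ over $t$ and its neighbors. Hence $\mu(B(x,R))$ is comparable to $R^p$.

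\emph{Minimality.} Suppose that $d'$ is a $Q'$-regular metric on $X$, quasisymmetric to $d$, with $Q'<p$. Each $X_t$ contains a $d'$-ball, of radius comparable to $\diam_{d'}X_t$, that misses all other tiles of its level. Indeed, we may center it in the middle tile of a rung and use quasisymmetry. So the sum of $(\diam_{d'}X_t)^{Q'}$ over the tiles of level $n$ is bounded independently of $n$.

Give each edge $tt'$ of $H_n$ the weight $\rho_n=\diam_{d'}X_t+\diam_{d'}X_{t'}$. Then $\|\rho_n\|\to0$, because $Q'<p$. Each crossing of a fixed tile of level $0$ has $\rho_n$-length at least the $d'$-distance between the two neighbors of that tile, which is positive. Hence $A_n\to0$, contradicting Lemma \ref{lem:exponent}.

So $p$ is the Ahlfors regular conformal dimension $Q_m$, and $d$ attains it. By Theorem \ref{thm:BK}, $(X,d)$ is $Q_m$-Loewner. The bounds on $Q_m$ follow from the inequalities $(9a)^{p-1}\geq2$ and $(2a)^{p-1}\leq C$ of Lemma \ref{lem:exponent}.
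\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
Fix $m\geq m_0$. By Selberg's lemma, $\Gamma_m$ has a torsion-free subgroup of finite index. Its quotient of the convex set in the proof of Lemma \ref{lem:boundary} is a compact hyperbolic $3$-manifold with totally geodesic boundary, and its limit set is $\partial\Gamma_m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The space $(X,d,\mu)$ is a PI space. Its analytic dimension is positive and is at most its Assouad dimension \cite[Corollary 8.5]{GCD15}, which is $Q_m<2$. So the analytic dimension is one. The numbers $Q_m$ are greater than $1$ and tend to $1$, so they take infinitely many values. They are quasi-isometry invariants of the groups $\Gamma_m$.
\end{proof}

\end{document}
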